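\documentclass[reqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dm}{dm}
\DeclareMathOperator{\DM}{DM}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title{A Weyl law for the min-max spectrum of loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the distribution of the min-max values of the length on the based
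loop space of a closed Riemannian manifold with finite fundamental group.
Gromov found their order of growth in 1978. We prove that they obey a Weyl
law, for every metric and every coefficient field, whenever the Betti numbers
of the loop space grow polynomially. The same holds for the rational homology
of the free loop space of a compact simply connected Lie group. On every closed
simply connected manifold, we also show that the least length to which all
$k$-parameter families of paths can be shortened is asymptotic to a constant
times $k$.
\end{abstract}
\maketitle

\section{Introduction}

This article is about a problem that goes back to Gromov \cite{Gro78}: to
describe the asymptotic distribution of the min-max values of the length on a
loop space, as Weyl's law does for the eigenvalues of the Laplacian.
We first fix the definitions.
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$ with
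finite fundamental group. Let $PM:=H^1([0,1],M)$ be its path space and
$L:PM\to\R$ the length. We write $\Omega=\Omega_{p,q}$ for the space of paths
from $p$ to $q$, and $\Lambda$ for the free loop space. Given a field $\K$,
the \emph{level} of a class $\alpha\in H_*(\Omega;\K)$ is
\[
  c(\alpha):=\inf\big\{\lambda\geq0 \ \big|\
  \alpha\text{ is in the image of } H_*(\Omega\cap\{L\leq\lambda\};\K)\big\}.
\]
The classes of level at most $\lambda$ form a graded subspace $F_\lambda$.
We set
\[
  N(\lambda):=\dim F_\lambda,\qquad N(\lambda,k):=\dim (F_\lambda)_{\leq k},
\]
where the subscript $\leq k$ selects the degrees at most $k$. The numbers
$\lambda_j:=\inf\{\lambda\mid N(\lambda)\geq j\}$ form the \emph{min-max
spectrum} of $\Omega$. Each of them is the length of a geodesic from $p$ to
$q$. The same definitions applied to $\Lambda$ give counting functions
$N_\Lambda$.

Gromov proved that there is a constant $C>0$ such that
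\begin{equation}\label{eq:Gromov}
  \deg\alpha\leq C(c(\alpha)+1)\quad\text{and}\quad
  c(\alpha)\leq C(\deg\alpha+1)
\end{equation}
for every non-zero homogeneous class $\alpha$, on $\Omega$ as well as on
$\Lambda$ (see \cite{Gro78}, \cite[Theorem~7.3]{Gro99} and
\cite[Chapter~5]{Pat99}). Hence $N$ is bounded by a polynomial if and only if
the Betti numbers of $\Omega$ are. In this case $M$ is said to be
\emph{$\K$-elliptic}. For instance, the quotient of a compact simply connected
Lie group by a closed connected subgroup is elliptic over every field
(see \cite[\S5]{JM16}). The estimate (\ref{eq:Gromov}) determines $N$ only up
to a bounded change of scale.

\begin{question}\label{q:weyl}
  If $M$ is $\K$-elliptic, is $N(\lambda)$ asymptotic to $a\lambda^r$ for some
  constants $a,r>0$?
\end{question}

For the volume spectrum, the corresponding conjecture of Gromov was proved by
Liokumovich--Marques--Neves \cite{LMN18}. For loop spaces with an arbitrary
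metric, the only exact asymptotics that we know of concern manifolds of rank
one. Hingston--Rademacher \cite{HR13} proved that
$\deg\alpha-\bar\alpha\,c(\alpha)$ is bounded on the free loop space of $S^n$,
$n\geq3$, for some constant $\bar\alpha$. Cieliebak--Oancea--Shelukhin
\cite{COS26} extended this resonance theorem to other compact rank one
symmetric spaces. In those cases $r=1$. A related question of Paternain asks
how the total Betti number of $\Omega\cap\{L\leq\lambda\}$ grows
\cite[\S3.1]{BM21}; the function $N$ counts the part of this homology that
survives in $\Omega$.

The second inequality of (\ref{eq:Gromov}) comes from a shortening theorem for
families of paths, which raises a question that does not involve ellipticity.

\begin{definition}
  A \emph{$k$-parameter family} is a continuous map $P\to PM$, where $P$ is a
  compact polyhedron of dimension at most $k$. The \emph{width} $w_k$ is the
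  infimum of the numbers $\lambda$ such that every $k$-parameter family is
  homotopic, keeping the endpoints of each path fixed, to a family of paths of
  length at most $\lambda$.
\end{definition}

Gromov's argument shows that $w_k$ lies between two increasing affine functions
of $k$ when $M$ is simply connected. Quantitative versions of this argument
were developed by Nabutovsky--Rotman \cite{NR13}.

\begin{question}\label{q:width}
  If $M$ is simply connected, does $w_k/k$ converge?
\end{question}

We answer both questions positively. We begin with the second one.

\begin{thm}\label{thm:width}
  Let $M$ be a closed simply connected Riemannian manifold of dimension
  $n\geq2$. Then $w_k/k$ converges to a number $w\in(0,+\infty)$, and
  $w_k\geq w\,(k-3n)$ for every $k$.
\end{thm}

Our main result answers Question~\ref{q:weyl}. It also gives the joint
distribution of degrees and levels. By a convex body, we mean a compact convex
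set with non-empty interior.

\begin{thm}\label{thm:weyl}
  Let $M$ be a closed Riemannian manifold of dimension at least $2$ with finite
  fundamental group, and assume that $M$ is $\K$-elliptic. There are positive
  integers $r,\nu,d_1,\ldots,d_r$, independent of the metric, and a convex body
  $D\subset[0,+\infty)^r$ containing $0$, such that for all $p,q\in M$ and all
  $\tau\in(0,+\infty]$,
  \[
    \lim_{\lambda\to+\infty}\frac{N(\lambda,\tau\lambda)}{\lambda^r}
    =\nu\,\vol\{x\in D\mid d_1x_1+\cdots+d_rx_r\leq\tau\}.
  \]
  In particular, with $a:=\nu\vol(D)$,
  \[
    N(\lambda)\sim a\lambda^r\quad\text{and}\quad\lambda_j\sim(j/a)^{1/r}.
  \]
\end{thm}

When $p$ and $q$ are not conjugate along any geodesic, the Morse inequalities
give at least $N(\lambda,\tau\lambda)$ geodesics from $p$ to $q$ of length at
most $\lambda$ and index at most $\tau\lambda$. Theorem~\ref{thm:weyl} thus
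gives a leading term for this lower bound.

As an example, take the product of two unit spheres $S^3\times S^3$ and a
generic pair $(p,q)$. The geodesics from $p$ to $q$ are labelled by
$(j_1,j_2)\in\N^2$. They have index $2j_1+2j_2$ and length
$\pi(j_1^2+j_2^2)^{1/2}+O(1)$, and the Morse inequalities are equalities since
all indices are even. The formula of Theorem~\ref{thm:weyl} holds with $\nu=1$,
$d_1=d_2=2$, and $D$ a quarter of the disc of radius $1/\pi$. The ratios of
degree to level accumulate on the whole interval $[2/\pi,2\sqrt2/\pi]$. So
these ratios need not converge in higher rank, and the limit distribution of
Theorem~\ref{thm:weyl} takes the place of the constant $\bar\alpha$.

The extreme slopes also converge. Let $\dm(\lambda)$ be the largest $k$ such
that $F_\lambda$ contains all classes of degree at most $k$, and let
$\DM(\lambda)$ be the largest degree in which $F_\lambda$ is non-zero. These
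are homological versions of the functions considered by Gromov.

\begin{cor}\label{cor:slopes}
  Under the assumptions of Theorem~\ref{thm:weyl}, the ratios
  $\dm(\lambda)/\lambda$ and $\DM(\lambda)/\lambda$ have finite positive limits.
\end{cor}

For free loops, whose levels are lengths of closed geodesics, we treat Lie
groups. The metric is not assumed to have any invariance.

\begin{thm}\label{thm:free}
  Let $M$ be a compact simply connected Lie group of rank $r\geq1$ with an
  arbitrary Riemannian metric, and let $\K=\Q$. Let $d_1+1,\ldots,d_r+1$ be the
  degrees of the generators of the exterior algebra $H^*(M;\Q)$. There is a
  convex body $D\subset[0,+\infty)^r$ containing $0$ such that for all
  $\tau\in(0,+\infty]$,
  \[
    \lim_{\lambda\to+\infty}\frac{N_\Lambda(\lambda,\tau\lambda)}{\lambda^r}
    =2^r\vol\{x\in D\mid d_1x_1+\cdots+d_rx_r\leq\tau\}.
  \]
\end{thm}

Let us state the limits of these results. We obtain no remainder estimate,
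whereas \cite{HR13} gives a bounded one for spheres. We do not treat the free
loop space of a general elliptic manifold. When $M$ is not elliptic, we do not
know whether $\lambda^{-1}\log N(\lambda)$ or $\dm(\lambda)/\lambda$ converges.

Theorem~\ref{thm:width} is proved in the polygonal model of the path space used
by Gromov. The new step is to cut all the paths of a family, continuously, into
pieces that each depend on few parameters.

Theorem~\ref{thm:weyl} rests on the subadditivity of levels under products, an
idea that goes back to Schwarz \cite{Sch58} for based loops and to
Goresky--Hingston \cite{GH09} for free loops. On a polynomial subalgebra of the
loop homology, subadditivity gives a limit shape by the method of Okounkov
bodies \cite{Oko96,KK12}, in the filtered form due to Boucksom--Chen
\cite{BC11}. F\'elix--Halperin--Thomas \cite{FHT91} showed that in positive
characteristic the loop homology of an elliptic space is a finite module over
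such a subalgebra. This is not yet enough, because multiplication by a module
generator could lower levels by an unbounded amount. We control this with the
coproduct: each $F_\lambda$ is a subcoalgebra. In Theorem~\ref{thm:free}, the
Batalin--Vilkovisky operator plays the role of the coproduct, much as in
Shelukhin's work on string point invertibility \cite{She22}.

\subsection*{Organization of the paper}
Section~\ref{se:paths} deals with families of paths and contains the proof of
Theorem~\ref{thm:width}. Section~\ref{se:elliptic}, which is independent of
it, deals with elliptic manifolds and contains the proofs of
Theorem~\ref{thm:weyl}, Corollary~\ref{cor:slopes} and Theorem~\ref{thm:free}.

\section{Families of paths}\label{se:paths}

In this section, $M$ is simply connected. Two families are called
\emph{equivalent} if they are homotopic with fixed endpoints. We will freely
use the continuity on $PM$ of three operations: concatenation, composition with
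a smooth map, and the affine restriction
$(\gamma,a,b)\mapsto\big(t\mapsto\gamma(a+t(b-a))\big)$.

\subsection{The polygonal model}

Let $\varepsilon>0$ be smaller than the injectivity radius. Fix a smooth
triangulation of $M$ whose simplices have diameter less than $\varepsilon$, and
let $t_v$ be the barycentric coordinate of the vertex $v$. For $x\in M$, set
\[
  \supp x:=\{v\mid t_v(x)>0\},\qquad \dim x:=\#\supp x-1.
\]
For an integer $J\geq1$, let $Z_J\subset M^{J+1}$ be the set of sequences
$z=(x_0,\ldots,x_J)$ in which any two consecutive points lie in a common closed
simplex. It is a finite complex whose cells are products of simplices. The open
cell containing $z$ has dimension $\sum_i\dim x_i$. Let $\Gamma(z)\in PM$ be the
path that passes through $x_i$ at time $i/J$ and is affine in barycentric
coordinates in between. The map $\Gamma:Z_J\to PM$ is continuous, since it is
continuous on each closed cell.

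The function $x\mapsto\dim x$ is not continuous. The next lemma bounds it by
continuous weights with a controlled sum.

\begin{lem}\label{lem:model}
  Let $f:P\to PM$ be a $k$-parameter family. There are an integer $J$, a
  continuous map $z=(x_0,\ldots,x_J):P\to Z_J$ and continuous functions
  $u_0,\ldots,u_J:P\to[0,+\infty)$ such that
  \[
    \dim x_i\leq u_i\quad\text{for all }i,\qquad\sum_{i=0}^Ju_i\leq k.
  \]
  Moreover, $f$ is equivalent to a concatenation
  $\eta\cdot(\Gamma\circ z)\cdot\eta'$, where $\eta$ and $\eta'$ are families of
  paths of length less than $\varepsilon$.
\end{lem}

\begin{proof}
  Set $\delta:=1/(n+2)$. Every point has a barycentric coordinate larger than
  $\delta$. We can therefore define a continuous map $\rho:M\to M$ by requiring
  the coordinates of $\rho(x)$ to be proportional to $\max(t_v(x)-\delta,0)$.
  Then $\supp\rho(x)=\{v\mid t_v(x)>\delta\}$, and the continuous function
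  \[
    \mu(x):=\sum_v\min\big(1,t_v(x)/\delta\big)-1
  \]
  satisfies
  \begin{equation}\label{eq:mu}
    \dim\rho(x)\leq\mu(x)\leq\dim x.
  \end{equation}

  By compactness of $P$, we can choose $J$ so that
  $|t_v(\gamma(t))-t_v(\gamma(t'))|<\delta$ for every path $\gamma$ of the
  family, every vertex $v$ and all $|t-t'|\leq1/J$. It follows that
  \begin{equation}\label{eq:supp}
    \supp\rho(\gamma(t'))\subset\supp\gamma(t)\quad\text{if }|t-t'|\leq1/J.
  \end{equation}
  In particular, the sequences $(\rho(\gamma(i/J)))_i$ define a continuous map
  $P\to Z_J$.

  We push this map off the cells of dimension greater than $k$, in order of
  decreasing dimension, as in the cellular approximation theorem. For each such
  open cell, we perturb the map inside the cell so that it misses a point, and
  project radially from this point to the boundary. A point never leaves the
  closure of the open cell that contains it. We obtain a continuous map
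  $(x_0',\ldots,x_J'):P\to Z_J$ with
  \[
    \sum_i\dim x_i'\leq k,\qquad\supp x_i'\subset\supp\rho(\gamma(i/J)).
  \]
  Set $x_i:=\rho(x_i')$ and $u_i:=\mu(x_i')$. The sequence $z=(x_i)$ belongs to
  $Z_J$ because $\rho$ does not enlarge supports. The inequalities of the
  statement follow from (\ref{eq:mu}).

  By (\ref{eq:supp}), $\supp\Gamma(z)(t)\subset\supp\gamma(t)$ for every $t$, so
  $\Gamma(z)(t)$ and $\gamma(t)$ are at distance less than $\varepsilon$. Moving
  along the minimizing geodesics between these points gives a homotopy from $f$
  to $\Gamma\circ z$. Attaching the tracks of the two endpoints turns it into
  the required equivalence.
\end{proof}

We recall how Gromov's linear bounds follow.

\begin{lem}[Gromov]\label{lem:linear}
  There is $C'>0$ such that $k/C'-C'\leq w_k\leq C'(k+1)$ for all $k$.
\end{lem}

\begin{proof}
  Since $M$ is simply connected, there is a smooth map $\varphi:M\to M$,
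  smoothly homotopic to the identity, that is constant on the $1$-skeleton. In
  Lemma~\ref{lem:model}, at most $k$ of the points $x_i$ are not vertices. Hence
  all but at most $2k$ segments of $\Gamma(z)$ lie in the $1$-skeleton, and the
  length of $\varphi\circ\Gamma(z)$ is at most a constant times $k$. The homotopy
  from $\id$ to $\varphi$ moves the endpoints along tracks of bounded length.
  This gives the upper bound.

  By a theorem of Serre \cite[Chapter~IV]{Ser51}, there is a non-zero class
  $\alpha\in H_i(\Omega;\Q)$ with $k-n<i\leq k$. It is carried by a $k$-parameter
  family, so $c(\alpha)\leq w_k$. The first inequality of (\ref{eq:Gromov}) gives
  the lower bound.
\end{proof}

\subsection{Cutting a family}

\begin{prop}\label{prop:cut}
  Let $m,l\geq1$ and $k\geq0$ be integers with $k+1\leq ml$. Then
  \[
    w_k\leq m\,w_{l+3n}.
  \]
\end{prop}

\begin{proof}
  Let $f:P\to PM$ be a $k$-parameter family, and take $J$, $z=(x_i)$ and $(u_i)$
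  as in Lemma~\ref{lem:model}. All the objects below are functions of a point of
  $P$, which we omit from the notation. Write $\beta(t):=\Gamma(z)(t/J)$ for
  $t\in[0,J]$, so that $\beta(i)=x_i$.

  Let $W:[0,J]\to\R$ be the continuous function with $W(0)=0$ and slope
  $u_i+1/J$ on $[i-1,i]$. It is strictly increasing and $W(J)\leq k+1\leq ml$.
  Define $0=s_0<s_1<\cdots<s_m=J$ by $W(s_j)=jW(J)/m$. The $s_j$ are continuous
  functions on $P$, and $W(s_j)-W(s_{j-1})\leq l$.

  For $1\leq j\leq m$, consider the sequence $y^j=(y^j_0,\ldots,y^j_J)$ given by
  \[
    y^j_i:=\beta\big(\min(\max(i,s_{j-1}),s_j)\big).
  \]
  Two consecutive terms are equal or lie on the same segment of $\beta$. Thus
  $y^j$ is a continuous map $P\to Z_J$, and $\Gamma(y^j)$ is a reparametrization
  of $\beta|_{[s_{j-1},s_j]}$.

  Let $Y\subset Z_J$ be the set of sequences $(y_i)$ for which there are
  indices $i_0<i_1$ with
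  \[
    y_0=\cdots=y_{i_0},\qquad y_{i_1}=\cdots=y_J,\qquad
    \sum_{i_0<i<i_1}\dim y_i\leq l+n.
  \]
  In barycentric coordinates, $Y$ is a finite union of compact convex polytopes
  of dimension at most $n+(l+n)+n$. It is therefore a compact polyhedron of
  dimension at most $l+3n$.

  We claim that $y^j\in Y$. Take $i_0=\lfloor s_{j-1}\rfloor$ and
  $i_1=\lceil s_j\rceil$. If $i_0<i<i_1$, then $y^j_i=x_i$. All these indices
  except possibly the smallest satisfy $[i-1,i]\subset[s_{j-1},s_j]$, so the sum
  of the corresponding $u_i$ is at most $W(s_j)-W(s_{j-1})\leq l$. The smallest
  index contributes at most $n$ to the sum of the dimensions. This proves the
  claim.

  The concatenation $\Gamma(y^1)\cdots\Gamma(y^m)$, with equal time for each
  factor, has the form $\beta\circ\theta$. Here $\theta:[0,1]\to[0,J]$ satisfies
  $\theta(0)=0$ and $\theta(1)=J$, and is affine on each of the $mJ$ intervals of
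  the uniform subdivision, with values depending continuously on the point of
  $P$. Interpolating linearly between $\theta$ and $t\mapsto Jt$ shows that this
  concatenation is equivalent to $\Gamma\circ z$.

  By the definition of the widths, the family $\Gamma|_Y$ is equivalent to a
  family of paths of length at most $w_{l+3n}+\varepsilon$. We compose this
  homotopy with each of the maps $y^j$. Since it fixes the endpoints, the $m$
  resulting homotopies can be concatenated. Hence $f$ is equivalent to a family
  of paths of length at most $m(w_{l+3n}+\varepsilon)+2\varepsilon$. As
  $\varepsilon$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:width}}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
  Set $w:=\inf_{l\geq1}w_{l+3n}/l$. By definition, $w_k\geq w\,(k-3n)$ for all
  $k$, so $\liminf w_k/k\geq w$. For a fixed $l$, Proposition~\ref{prop:cut} with
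  $m=\lceil(k+1)/l\rceil$ gives $\limsup w_k/k\leq w_{l+3n}/l$. Therefore
  $w_k/k\to w$. By Lemma~\ref{lem:linear}, this limit is finite and positive.
\end{proof}

\section{The elliptic case}\label{se:elliptic}

\subsection{The length filtration}\label{se:filtration}

We first make two reductions. The groups $H_*(\Omega;\K)$ and the subspaces
$F_\lambda$ are obtained from those over the prime field by extension of
scalars. We can thus assume that $\K$ is a prime field.

Next, let $\widetilde M$ be the universal cover and $\tilde p$ a lift of $p$.
The space $\Omega_{p,q}$ is the disjoint union of the path spaces from
$\tilde p$ to the lifts of $q$. Fix a base point $o\in\widetilde M$. Attaching
fixed minimizing geodesics at both ends gives a homotopy equivalence from each
of these spaces to the space of loops at $o$. This equivalence and its inverse
increase lengths by at most a constant $A$. If $\widetilde N$ is the counting
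function of the loops at $o$, we get
\begin{equation}\label{eq:cover}
  |\pi_1(M)|\,\widetilde N(\lambda-A,k)\leq N(\lambda,k)\leq
  |\pi_1(M)|\,\widetilde N(\lambda+A,k).
\end{equation}

Until the end of Section~\ref{se:subalgebra}, we assume that $M$ is simply
connected and $p=q$. Then $H:=H_*(\Omega;\K)$ is a connected cocommutative
graded Hopf algebra of finite type. Its product is induced by concatenation and
its coproduct $\psi$ by the diagonal of $\Omega$. It is infinite-dimensional by
Serre's theorem \cite{Ser51}.

\begin{lem}\label{lem:filtration}
  The subspaces $F_\lambda$ are finite-dimensional and exhaust $H$. One has
  $1\in F_0$ and, for all $\lambda,\lambda'\geq0$,
  \[
    F_\lambda\cdot F_{\lambda'}\subset F_{\lambda+\lambda'},\qquad
    \psi(F_\lambda)\subset F_\lambda\otimes F_\lambda.
  \]
\end{lem}

\begin{proof}
  The first sentence follows from (\ref{eq:Gromov}). The unit is the class of
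  the constant loop, and the statement on products holds because length is
  additive under concatenation.

  Let $I_\mu$ be the image of $H_*(\Omega\cap\{L\leq\mu\};\K)$ in $H$. A
  continuous map induces a morphism of coalgebras in homology, so
  $\psi(I_\mu)\subset I_\mu\otimes I_\mu$. Now
  $F_\lambda=\bigcap_{\mu>\lambda}I_\mu$ is a monotone intersection of
  finite-dimensional spaces. Hence $F_\lambda=I_\mu$ for some $\mu>\lambda$.
\end{proof}

\subsection{Reduction to a subalgebra}\label{se:subalgebra}

For $m\in\N^r$, write $|m|:=m_1+\cdots+m_r$. For $x\in\R^r$, write
$d\cdot x:=d_1x_1+\cdots+d_rx_r$.

\begin{definition}
  A graded algebra $B$ is \emph{almost polynomial} of type $(d_1,\ldots,d_r)$ if
  it has homogeneous elements $e_i$ of degrees $d_i>0$ with the following two
  properties. The ordered monomials $e^m:=e_1^{m_1}\cdots e_r^{m_r}$,
  $m\in\N^r$, form a basis of $B$. For all $m$ and $m'$, the difference
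  $e^me^{m'}-e^{m+m'}$ is a combination of monomials $e^{m''}$ with
  $|m''|<|m|+|m'|$.
\end{definition}

We use the following structure theorem. It combines the finiteness of the depth
of $H$ \cite{FHLT89} with Theorems~B and~C of \cite{FHT91}. In the form given
here, it is found in \cite[Theorems~4.2, 4.4 and~4.5]{JM16}.

\begin{thm}[F\'elix--Halperin--Thomas]\label{thm:FHT}
  Assume that $M$ is simply connected and $\K$-elliptic. In characteristic zero,
  $H$ is the enveloping algebra of a finite-dimensional graded Lie algebra
  $\mathcal L$. In positive characteristic, $H$ is a finitely generated module
  over a finitely generated central Hopf subalgebra $Z$.
\end{thm}

\begin{cor}\label{cor:structure}
  If $M$ is simply connected and $\K$-elliptic, then $H$ has an almost
  polynomial Hopf subalgebra $B$, with $r\geq1$, over which it is a free right
  module of finite rank.
\end{cor}

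\begin{proof}
  In characteristic zero, let $B$ be the enveloping algebra of the even part of
  $\mathcal L$. By the Poincar\'e--Birkhoff--Witt theorem, $B$ is almost
  polynomial and $H$ is free of finite rank over it.

  In positive characteristic, Borel's theorem \cite[Theorem~7.11]{MM65} gives an
  isomorphism of algebras $Z\simeq\K[y_1,\ldots,y_r]\otimes Z'$, with $Z'$
  connected and finite-dimensional. Let $s$ be a power of the characteristic so
  large that every product of $s$ elements of positive degree of $Z'$ vanishes.
  The $s$-th powers of the homogeneous elements of $Z$ then generate the
  polynomial algebra $B:=\K[y_1^s,\ldots,y_r^s]$. Write
  $\psi(y_i)=\sum y'\otimes y''$ with homogeneous factors in $Z$. The terms of
  this sum commute with each other, since $y_i$ has even degree unless the
  characteristic is $2$. Therefore
  \[
    \psi(y_i^s)=\sum\pm(y')^s\otimes(y'')^s\in B\otimes B,
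  \]
  and $B$ is a Hopf subalgebra. The module $H$ is finitely generated over $B$. It
  is free because a connected Hopf algebra is free over each of its Hopf
  subalgebras \cite[Theorem~4.4]{MM65}.

  In both cases, $r\geq1$ because $H$ is infinite-dimensional.
\end{proof}

Fix such a $B$, and a homogeneous basis $h_1,\ldots,h_{\nu_0}$ of $H$ as a right
$B$-module, with $\deg h_1\leq\cdots\leq\deg h_{\nu_0}$. These choices do not
involve the metric. Set $G_\lambda:=F_\lambda\cap B$.

\begin{lem}\label{lem:leading}
  If $\alpha=h_1b_1+\cdots+h_jb_j$ belongs to $F_\lambda$, with
  $b_1,\ldots,b_j\in B$, then $b_j\in G_\lambda$.
\end{lem}

\begin{proof}
  Let $B^+$ be the part of positive degree of $B$. We have
  $H=\bigoplus_i\K h_i\oplus HB^+$. Let $\theta:H\to\K$ be the linear form that
  sends $h_j$ to $1$ and vanishes on $HB^+$ and on the other $h_i$. It vanishes
  in every degree other than $\deg h_j$.

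  Let $b\in B$ and $i\leq j$, and write $\psi(h_i)=\sum h'\otimes h''$ with
  homogeneous factors. Since $B$ is a Hopf subalgebra,
  $\psi(b)\in1\otimes b+B^+\otimes B$. As $\theta$ vanishes on $HB^+$,
  \[
    (\theta\otimes\id)\psi(h_ib)=(\theta\otimes\id)\big(\psi(h_i)\psi(b)\big)
    =\sum\theta(h')\,h''b.
  \]
  Every term of $\psi(h_i)$ other than $h_i\otimes1$ satisfies
  $\deg h'<\deg h_i\leq\deg h_j$. The last sum is therefore $\theta(h_i)b$. It
  follows that $b_j=(\theta\otimes\id)\psi(\alpha)$. By
  Lemma~\ref{lem:filtration}, this element lies in $F_\lambda$.
\end{proof}

\begin{prop}\label{prop:sandwich}
  There is a constant $A$ such that, for all $\lambda\geq A$ and all
  $k\in[0,+\infty]$,
  \[
    \nu_0\dim(G_{\lambda-A})_{\leq k-A}\leq N(\lambda,k)\leq
    \nu_0\dim(G_\lambda)_{\leq k}.
  \]
\end{prop}

\begin{proof}
  Take $A$ larger than the degrees and the levels of the $h_i$. The direct sum
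  $\bigoplus_ih_i\,(G_{\lambda-A})_{\leq k-A}$ is contained in
  $(F_\lambda)_{\leq k}$, which gives the first inequality.

  For the second, set $V_j:=(F_\lambda)_{\leq k}\cap(h_1B+\cdots+h_jB)$, with
  $V_0=0$. By Lemma~\ref{lem:leading}, the coefficient of $h_j$ defines a linear
  map $V_j\to(G_\lambda)_{\leq k}$. Its kernel is $V_{j-1}$. It remains to sum
  the dimensions over $j$.
\end{proof}

\subsection{The limit shape}

The next proposition is a case of the theory of Okounkov bodies of filtered
algebras \cite{BC11,KK12}. We give a direct proof, which also covers the
non-commutative algebras that occur here.

\begin{prop}\label{prop:shape}
  Let $B$ be almost polynomial of type $(d_1,\ldots,d_r)$, with $r\geq1$. Let
  $(G_\lambda)_{\lambda\geq0}$ be an increasing and exhaustive family of graded
  subspaces such that, for some $C>0$,
  \[
    1\in G_0,\qquad G_\lambda\cdot G_{\lambda'}\subset G_{\lambda+\lambda'},
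    \qquad G_\lambda\subset B_{\leq C(\lambda+1)}.
  \]
  There is a convex body $D\subset[0,+\infty)^r$ containing $0$ such that, for
  all $\tau\in(0,+\infty]$ and all $A,A'\in\R$,
  \[
    \lim_{\lambda\to+\infty}\lambda^{-r}\dim(G_{\lambda+A})_{\leq\tau\lambda+A'}
    =\vol\{x\in D\mid d\cdot x\leq\tau\}.
  \]
\end{prop}

\begin{proof}
  Order $\N^r$ first by $|m|$, then lexicographically. This total order is
  compatible with addition. For a non-zero homogeneous $b\in B$, let $v(b)$ be
  the largest exponent of a monomial that occurs in $b$. Then
  $\deg b=d\cdot v(b)$. Since $B$ is almost polynomial, the product of two such
  elements is non-zero and $v(bb')=v(b)+v(b')$.

  Let $S_\lambda\subset\N^r$ be the set of values of $v$ on the non-zero
  homogeneous elements of $G_\lambda$. Gaussian elimination in each degree gives
  \begin{equation}\label{eq:count}
    \dim(G_\lambda)_{\leq k}=\#\{m\in S_\lambda\mid d\cdot m\leq k\}.
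  \end{equation}
  Moreover, $S_\lambda+S_{\lambda'}\subset S_{\lambda+\lambda'}$. The function
  \[
    \ell(m):=\inf\{\lambda\mid m\in S_\lambda\}
  \]
  is thus finite and subadditive on $\N^r$, with $\ell(0)=0$. For $j\geq1$, we
  have
  \[
    j\,d\cdot m\leq C(\ell(jm)+1)\leq C(j\ell(m)+1).
  \]
  Letting $j\to+\infty$ gives $d\cdot m\leq C\ell(m)$. In particular,
  $\ell(m)>0$ for $m\neq0$.

  Let $D$ be the closed convex hull of $0$ and the points $m/\ell(m)$, $m\neq0$.
  It lies in $[0,+\infty)^r\cap\{d\cdot x\leq C\}$ and contains a positive
  multiple of each vector of the standard basis. So $D$ is a convex body, and by
  construction
  \begin{equation}\label{eq:outer}
    S_\lambda\subset\lambda D.
  \end{equation}

  Now take finitely many non-zero vectors $m^1,\ldots,m^J\in\N^r$, including the
  standard basis. Let $\Pi$ be the convex hull of $0$ and the points
  $m^j/\ell(m^j)$. Every $m\in\N^r\cap\lambda\Pi$ can be written
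  \[
    m=\sum_jt_jm^j,\qquad t_j\geq0,\qquad\sum_jt_j\ell(m^j)\leq\lambda.
  \]
  The vector $m':=m-\sum_j\lfloor t_j\rfloor m^j$ has non-negative integer
  coordinates, and $|m'|\leq\sum_j|m^j|$. It therefore belongs to a finite set
  that depends only on the $m^j$. By subadditivity,
  $\ell(m)\leq\lambda+\ell(m')$. Hence there is a constant $A_\Pi$ such that
  \begin{equation}\label{eq:inner}
    \N^r\cap\lambda\Pi\subset S_{\lambda+A_\Pi}\quad\text{for all }\lambda\geq0.
  \end{equation}

  Set $D_\tau:=D\cap\{d\cdot x\leq\tau\}$ and
  $\Pi_\tau:=\Pi\cap\{d\cdot x\leq\tau\}$. These are convex bodies containing
  $0$. Fix $\varepsilon\in(0,1)$. By (\ref{eq:outer}) and (\ref{eq:inner}), for
  large $\lambda$,
  \[
    \N^r\cap(1-\varepsilon)\lambda\Pi_\tau\subset
    \{m\in S_{\lambda+A}\mid d\cdot m\leq\tau\lambda+A'\}\subset
    \N^r\cap(1+\varepsilon)\lambda D_\tau.
  \]
  The number of lattice points in the dilate by $\lambda$ of a convex body is
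  asymptotic to $\lambda^r$ times its volume. We use (\ref{eq:count}) and let
  $\varepsilon\to0$. The lower and upper limits of the quantity in the statement
  then lie between $\vol(\Pi_\tau)$ and $\vol(D_\tau)$.

  Finally, let the finite set $\{m^j\}$ increase to $\N^r\setminus\{0\}$. The
  union of the polytopes $\Pi$ is a dense convex subset of $D$, so it contains
  the interior of $D$. Therefore $\vol(\Pi_\tau)\to\vol(D_\tau)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:weyl}, Corollary~\ref{cor:slopes} and
Theorem~\ref{thm:free}}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
  The universal cover $\widetilde M$ is $\K$-elliptic. We apply
  Section~\ref{se:subalgebra} to its loops at $o$. By
  Lemma~\ref{lem:filtration} and the first inequality of (\ref{eq:Gromov}), the
  family $G_\lambda=F_\lambda\cap B$ satisfies the assumptions of
  Proposition~\ref{prop:shape}. Let $D$ be the resulting convex body.

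  By (\ref{eq:cover}) and Proposition~\ref{prop:sandwich}, there is a constant
  $A$ such that, with $\nu:=|\pi_1(M)|\,\nu_0$ and for large $\lambda$,
  \[
    \nu\dim(G_{\lambda-A})_{\leq\tau\lambda-A}\leq N(\lambda,\tau\lambda)\leq
    \nu\dim(G_{\lambda+A})_{\leq\tau\lambda}.
  \]
  After division by $\lambda^r$, both sides tend to
  $\nu\vol\{x\in D\mid d\cdot x\leq\tau\}$. The case $\tau=+\infty$ reads
  $N(\lambda)\sim a\lambda^r$. Since $N$ is non-decreasing, this implies
  $\lambda_j\sim(j/a)^{1/r}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slopes}]
  The homotopy equivalences of Section~\ref{se:filtration} change levels by a
  bounded amount, so we can assume that $M$ is simply connected and $p=q$.

  Let $T(\lambda)$ be the top degree of $G_\lambda$. By Lemma~\ref{lem:leading},
  \[
    T(\lambda)\leq\DM(\lambda)\leq T(\lambda)+\deg h_{\nu_0}.
  \]
  A product of non-zero homogeneous elements of $B$ is non-zero, so $T$ is
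  superadditive. It is also non-decreasing and unbounded, and it is at most
  $C(\lambda+1)$. By Fekete's lemma, $T(\lambda)/\lambda$ has a finite positive
  limit. The same is then true of $\DM(\lambda)/\lambda$.

  Let $\sigma(k)$ be the largest level of a class of degree at most $k$. The
  algebra $H$ is generated by the $e_i$ and the $h_i$. Let $g$ bound their
  degrees. A word of degree at most $ml$ in these generators splits into at most
  $m$ words of degree at most $l+g$: one repeatedly removes the shortest initial
  subword of degree at least $l$. Hence $\sigma(ml)\leq m\,\sigma(l+g)$. As in
  the proof of Theorem~\ref{thm:width}, it follows that $\sigma(k)/k$ converges
  to $\inf_l\sigma(l+g)/l<+\infty$. This limit is positive, by
  (\ref{eq:Gromov}) applied to the powers of $e_1$. Since $\dm(\lambda)$ is the
  largest $k$ with $\sigma(k)\leq\lambda$, the ratio $\dm(\lambda)/\lambda$
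  converges to its reciprocal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
  Let $\mathbb H_*:=H_{*+n}(\Lambda;\Q)$, with the Chas--Sullivan product
  $\bullet$ and the operator $\Delta$ induced by the rotation of loops. Its unit
  is the fundamental class of the constant loops, which has level $0$. For all
  classes $\alpha$ and $\beta$,
  \begin{equation}\label{eq:CS}
    c(\alpha\bullet\beta)\leq c(\alpha)+c(\beta),\qquad
    c(\Delta\alpha)\leq c(\alpha).
  \end{equation}
  The second inequality holds because rotations preserve length. The first is
  \cite[Proposition~5.3]{GH09}. There, levels are defined with the square root of
  the energy. This gives the same numbers, since a compact family of loops can
  be continuously reparametrized to have almost constant speed.

  The structure of $\mathbb H$ was computed by Hepworth \cite{Hep10} and Menichi
  \cite[Theorem~39]{Men11}. There is an isomorphism of algebras
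  \[
    \mathbb H\simeq E\otimes B,\qquad B=\Q[y_1,\ldots,y_r],
  \]
  where $\deg y_i=d_i$ and $E$ is the exterior algebra on generators $a_i$ of
  degrees $-d_i-1$. For a suitable choice of the signs of the generators,
  \[
    \Delta=\sum_{i=1}^r\frac{\partial}{\partial a_i}\otimes
    \frac{\partial}{\partial y_i}.
  \]
  Consequently,
  \[
    \frac{\partial\alpha}{\partial a_i}
    =\Delta(y_i\bullet\alpha)-y_i\bullet\Delta\alpha.
  \]
  By (\ref{eq:CS}), the operators $\partial/\partial a_i$ and
  $a_i\bullet{}$ raise levels by at most a constant. They generate the algebra
  $\operatorname{End}(E)\otimes\id$, which is finite-dimensional. So there is a
  constant $A$ such that every operator in this algebra raises levels by at most
  $A$.

  Let $(a_I)$ be the monomial basis of $E$. The operators
  $\sum_Ja_Jb_J\mapsto b_I$ and $\sum_Ja_Jb_J\mapsto a_Ib_\emptyset$ belong to
  $\operatorname{End}(E)\otimes\id$. Let $F_\lambda\subset\mathbb H$ be the
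  subspace of classes of level at most $\lambda$, and set
  $G_\lambda:=F_\lambda\cap B$. For $\lambda\geq A$, we obtain
  \[
    E\otimes G_{\lambda-A}\subset F_\lambda\subset E\otimes G_{\lambda+A}.
  \]
  The space $E$ has dimension $2^r$ and lies in degrees between $-n$ and $0$.
  Returning to the grading of $H_*(\Lambda;\Q)$, this gives
  \[
    2^r\dim(G_{\lambda-A})_{\leq\tau\lambda-n}\leq N_\Lambda(\lambda,\tau\lambda)
    \leq2^r\dim(G_{\lambda+A})_{\leq\tau\lambda}.
  \]
  By (\ref{eq:CS}) and (\ref{eq:Gromov}), the family $(G_\lambda)$ satisfies the
  assumptions of Proposition~\ref{prop:shape}, and the theorem follows.
\end{proof}

\end{document}
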